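# Linear compression of interactive communication via Poisson matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every two-party protocol with information cost $I$ on inputs $(X,Y)$ can be simulated exactly with $O(I+I(X;Y)+1)$ bits of expected communication, whatever its length and number of rounds. For independent inputs this is optimal up to constants, and it closes the gap between the lower bound $\Omega(I)$ and Sherstov's upper bound $O(I\log^2 I)$. The simulation uses the Poisson matching lemma of Li and Anantharam to resample part of a transcript conditionally on an event known to only one player.

## 1. Introduction

Alice and Bob hold inputs $(X,Y)\sim\mu$ from finite sets and run a finite randomized protocol. Its transcript $\Pi$ includes any public coins. The external and internal information costs are
$$I^{\rm ext}=I(XY;\Pi),\qquad I^{\rm int}=I(X;\Pi\mid Y)+I(Y;\Pi\mid X).$$
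They satisfy $I^{\rm int}\le I^{\rm ext}\le I^{\rm int}+I(X;Y)$. For independent inputs we write $I$ for their common value.

The *interactive compression problem* asks whether the protocol can be simulated with communication proportional to its information cost.

### Previous results

A single message can be compressed to $I^{\rm ext}+O(\log(I^{\rm ext}+2))$ expected bits [8, 11]. Compressing messages one at a time costs at least one bit per round, which may be far more than the information cost. For protocols of length $T$ with unrestricted rounds, the best bounds I know of are the following. All of them allow a constant simulation error.

| Inputs | Communication | Source |
|---|---|---|
| arbitrary | $\sqrt{I^{\rm int}T}\,\mathrm{polylog}\,T$ and $I^{\rm ext}\,\mathrm{polylog}\,T$ | Barak, Braverman, Chen, Rao [2] |
| arbitrary | $2^{O(I^{\rm int})}$ | Braverman [4] |
| arbitrary | $\mathrm{poly}(I^{\rm ext})\log\log T$ | Braverman, Kol [5] |
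| independent | $I^2\,\mathrm{polylog}\,I$ | Kol [9] |
| independent | $O(I\log^2 I)$ | Sherstov [12] |

These results leave open whether $O(I)$ bits suffice for independent inputs. For arbitrary inputs they do not: Ganor, Kol and Raz [7] proved an exponential gap, even for external information.

### New results

An *exact simulation* is an almost surely terminating protocol with shared and private randomness. Its output is determined by the messages and the shared randomness. On every input pair, the output has exactly the law of $\Pi$.

**Theorem 1.** There is an absolute constant $C$ such that, for every $\mu$, every protocol has an exact simulation whose expected communication under $\mu$ is at most
$$C\,\big(I^{\rm int}+I(X;Y)+1\big).$$
In particular, $O(I+1)$ bits suffice for independent inputs.

By data processing, every exact simulation needs at least $I^{\rm ext}$ expected bits. So the theorem is optimal, up to multiplicative and additive constants, whenever $I(X;Y)=O(I^{\rm ext}+1)$. It also shows that any superlinear separation of communication from information needs inputs whose mutual information is at least proportional to the communication.

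Let $D^\mu_\epsilon(F)$ be the least worst-case communication needed to compute a function or relation $F$ with error at most $\epsilon$ under $\mu$.

**Corollary 2 (direct sum).** For all $F,\mu,n$, all $\epsilon\ge0$ and all $\delta\in(0,1)$,
$$D^\mu_{\epsilon+\delta}(F)\le \frac{C}{\delta}\left(\frac{D^{\mu^n}_\epsilon(F^n)}{n}+I(X;Y)+1\right).$$

For product distributions this is a direct sum theorem with no logarithmic loss. The constants are large, and no computational efficiency is claimed.

### Method

As in [2], the players sample a transcript that is correct up to the point where one player's likelihood ratio becomes large. Only that player knows the point, and naming it is too expensive. As in [9, 12], the prior is used to discretize its location.

The new step is for this player to announce only a cell containing the point. He then *resamples the path through the cell, conditionally on his private stopping event*. This event can have arbitrarily small weight $z$. Poisson matching transmits the sample by an index whose mean scales as $1/z$, without the receiver knowing the event. The sample is needed with probability proportional to $z$, so the two factors cancel.

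If an attempt does not end at a public node, the players retry with twice the budget. Each doubling is paid for by information in the transcript, or by an event that is exponentially unlikely for independent inputs. A change of measure charges the latter events to $I(X;Y)$. Comparison with a product distribution is also used in [3].

## 2. Tools

Logarithms are natural. The letter $C$ denotes absolute constants that may change from line to line.

**Lemma 3 (Poisson matching; [10, Lemma 3] with $j=1$).** Let $Q$ be a distribution on a finite set. Let $(U_i,T_i)_{i\ge1}$ be a Poisson process with intensity $Q\times\mathrm{Leb}_{[0,\infty)}$, ordered by $T_i$. For a distribution $R\ll Q$, put
$$\Upsilon=\arg\min_i\; T_i\,Q(U_i)/R(U_i).$$
Then $U_\Upsilon\sim R$ and $\mathbb E[\Upsilon\mid U_\Upsilon]\le 1+R(U_\Upsilon)/Q(U_\Upsilon)$.

If the process is shared, a player who knows $R$ can therefore send a sample from $R$ by encoding $\Upsilon$ in at most $1+2\log_2\Upsilon$ bits. Every use below has a fresh process.

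### Change of measure

Let $\lambda=\mu_X\times\mu_Y$, and discard inputs of zero marginal probability. The *public history* $H$ of a protocol consists of its shared randomness and its messages.

We use the standard rectangle property. Under $\lambda$, given the public history at any time, Alice's input and private coins are independent of Bob's.

**Lemma 4.** Put $\Delta=I(X;Y)-I(X;Y\mid H)$, computed under $\mu$. Then $\Delta\ge0$, and every bounded function $\psi$ of $H$ satisfies
$$\mathbb E_\mu\psi\le\Delta+\ln\mathbb E_\lambda e^{\psi}.$$

*Proof.* The conditional law of $H$ given the inputs is the same under $\mu$ and $\lambda$. By the chain rule,
$$I(X;Y)=D(\mu\|\lambda)=D(\mathrm{Law}_\mu H\,\|\,\mathrm{Law}_\lambda H)+\mathbb E_\mu D\big(\mu(\cdot|H)\,\|\,\lambda(\cdot|H)\big).$$
Since $\lambda(\cdot|H)$ is a product measure, the last term is at least $I(X;Y\mid H)$. Thus the first divergence on the right is at most $\Delta$. The Donsker–Varadhan inequality gives the claim. ∎

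The fact that $\Delta\ge0$ is classical [1].

### Comparisons

The players will compare private numbers from a finite set, namely depths of nodes on a public path or $\infty$.

They take a median $m$ in the support of Alice's number under $\lambda$, conditioned on the public history. Each says whether his or her number is below, equal to, or above $m$. If both are below or both are above, they repeat. Otherwise the order is known. This procedure is always correct. It ends after boundedly many iterations, because each repetition shrinks the support.

**Lemma 5.** Suppose a protocol makes a bounded random number $\kappa$ of comparisons. Their total expected cost under $\mu$ is at most $C(\mathbb E_\mu\kappa+\Delta)$.

*Proof.* Under $\lambda$, independence and the choice of $m$ make each iteration inconclusive with conditional probability at most $1/2$. Start from $1$, and multiply by $3/2$ after each inconclusive iteration and by $1/2$ after each conclusive one. This gives a supermartingale.

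So if $\kappa'$ iterations are inconclusive, $\mathbb E_\lambda[(3/2)^{\kappa'}2^{-\kappa}]\le1$. By Lemma 4, $\ln(3/2)\,\mathbb E_\mu\kappa'\le \ln2\cdot\mathbb E_\mu\kappa+\Delta$. Each iteration costs four bits. ∎

### Protocol trees

Fix the public coins of the protocol to be simulated. It is then a random walk down a finite binary tree. At each node, the transition probabilities depend only on the input of the node's owner.

Write $u\preceq w$ if $u$ is an ancestor of $w$ or equals $w$. Write $[u,w]$ and $[u,w)$ for path segments. Let $P_{xy}(u)$ be the probability of visiting $u$, and put
$$Q(u)=\mathbb E_\lambda P_{XY}(u),\qquad Q_\mu(u)=\mathbb E_\mu P_{XY}(u).$$
The *completion* of a node on input $(x,y)$ is the leaf obtained by continuing the true walk from that node with fresh randomness.

**Balancing.** We may assume that all transition probabilities of $Q$ lie in $[1/3,2/3]$. First delete the $Q$-null nodes and contract forced moves. Now suppose the next bit $\beta$ takes one value, say $1$, with $Q$-probability $q<1/3$. Its owner draws $\beta$ privately. He sends $1$ if $\beta=1$. If $\beta=0$, he sends $1$ with probability $(1/2-q)/(1-q)$ and $0$ otherwise.

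The sent bit is uniform under $Q$. A zero reveals that $\beta=0$, and a one doubles the conditional probability that $\beta=1$. Repeat until $\beta$ is revealed or this probability reaches $1/3$. In the latter case, send $\beta$.

The new tree is finite, and its transcript determines the old one. Given the old transcript, the new one is independent of the inputs. So the external information under $\mu$ is unchanged.

**Likelihood ratios.** Let $f_x(u)$ be the product, over Alice's moves on the path to $u$, of her transition probability divided by that of $Q$. Define $g_y(u)$ likewise for Bob. Induction on depth gives
$$P_{xy}(u)=Q(u)f_x(u)g_y(u),\qquad \mathbb E f_X(u)=\mathbb E g_Y(u)=1. \tag{1}$$
Under $\lambda$, given a visit to $u$, the inputs are independent with laws $\mu_X(x)f_x(u)$ and $\mu_Y(y)g_y(u)$. One move multiplies $f_x$ or $g_y$ by at most $3$.

A player is *muted* from a stopping node if he uses the transitions of $Q$ from then on. If Alice is muted from $a\preceq w$ and Bob from $b\preceq w$, then $w$ has probability $Q(w)f_x(a)g_y(b)$.

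## 3. Private marks and public grids

Let $\Lambda\ge2$ be an absolute constant, to be chosen in Section 5. Constants $C$ do not depend on $\Lambda$, while constants $C_\Lambda\ge1$ may. For $j\ge0$ put
$$k_j=2^j,\qquad L_j=\Lambda k_j,\qquad \varepsilon_j=e^{-2k_j}.$$

We give the following definitions for Alice. Bob's are symmetric.

* A **$j$-cap** is the first node on a path at which $f_x\ge e^{L_j}$.
* A node is **$j$-low** if none of its proper ancestors is a $j$-cap. At such a node $f_x\le3e^{L_j}<e^{L_{j+1}}$.
* The **$j$-flags** are defined from the root down, together with auxiliary *anchors*. The root is an anchor. Let $u$ be an internal node with $f_x(u)>0$ that is not at or below a $j$-cap, and let $o\preceq u$ be the last anchor. Then $u$ is a $j$-flag if some child $u'$ has $|\ln(f_x(u')/f_x(o))|>\varepsilon_j/2$. The children of a flag are anchors.
* The **$j$-marks** are all $i$-caps and $i$-flags with $i\le j$.

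**Lemma 6.**

(a) Suppose $v$ is $j$-low for Alice, $f_x(v)>0$, and $[v,u)$ contains none of her $j$-marks. Then $e^{-\varepsilon_j}\le f_x(u)/f_x(v)\le e^{\varepsilon_j}$. The same holds for Bob.

(b) For every $(x,y)$, the expected total number of Alice's and Bob's $j$-marks on a $P_{xy}$-path is at most $N_j:=C_0\Lambda\varepsilon_j^{-3}$, where $C_0\ge1$ is absolute.

*Proof.* (a) All nodes of $[v,u]$ have the same last anchor. At each of them, $\ln f_x$ is within $\varepsilon_j/2$ of its value at that anchor.

(b) Stop the walk at Alice's $j$-cap or at a leaf, and cut it into pieces at the anchors. Each piece contains at most one flag before its endpoint.

Condition on a piece starting at $o$. Let $\rho$ be the ratio of the final to the initial value of $f_x$ on the piece. Let $\tilde P$ be the law of the piece with Alice muted from $o$. The true law has density $\rho$ with respect to $\tilde P$, so
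$$\mathbb E\ln\rho=\tilde{\mathbb E}[\rho\ln\rho-\rho+1].$$
The integrand is nonnegative. It is at least $\varepsilon_j^2/C$ when $|\ln\rho|>\varepsilon_j/2$.

A flag $u$ of the piece has $\tilde P(u)\ge e^{-\varepsilon_j/2}P_{xy}(u\mid o)$. It is owned by Alice, so under $\tilde P$ the child that caused the flag follows with probability at least $1/3$. Hence $\mathbb E\ln\rho$ is at least $\varepsilon_j^2/C$ times the probability that the piece has a flag.

The values $\ln\rho$ of all pieces sum to at most $L_j+\ln3$. So Alice has at most $CL_j\varepsilon_j^{-2}$ $j$-flags in expectation. She has at most one $j$-cap on a path. Summing over both players and all $i\le j$ gives (b). ∎

Let $h_j^{\rm A}(u)$ be the probability under $\lambda$, given a visit to $u$, that $u$ is a $j$-mark of Alice. Define $h_j^{\rm B}$ likewise, and put $h_j=h_j^{\rm A}+h_j^{\rm B}$. By Lemma 6(b),
$$\sum_u Q(u)h_j(u)\le N_j. \tag{2}$$
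Put
$$t_j(u)=\sum_{u'\preceq u}h_j(u'),\qquad \gamma_j=\varepsilon_j/N_j,\qquad n_j=\lceil N_j/(\gamma_j\varepsilon_j)\rceil .$$
Call $u$ a **$j$-tick** if $\lfloor t_j/\gamma_j\rfloor$ is larger at $u$ than at its parent. For the root, compare with $0$.

Let $G_0$ consist of the root and the leaves. For $j\ge1$, let $G_j$ consist of $G_{j-1}$, the first $n_j$ $j$-ticks on every path, and the children of those ticks. These *grids* are public. A path contains at most $B_j:=2+2\sum_{i=1}^j n_i$ nodes of $G_j$, and
$$\ln B_j\le 2\ln\Lambda+Ck_j. \tag{3}$$

For a non-leaf $v\in G_j$, the **cell** $\mathcal C_j(v)$ is the set of nodes $u$ for which $v$ is the last node of $G_j$ with $v\preceq u$. Its **exits** are the first nodes of $G_j$ strictly below $v$. Every $j$-cell lies in a $(j-1)$-cell.

A cell is **light** if $h_j$ sums to at most $\gamma_j$ along every path inside it. A root-to-leaf path is **$j$-bad** if one of the following holds:

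* it meets a $j$-cell that has more than one node and is not light;
* it contains a $j$-mark of each player within a single light $j$-cell.

**Lemma 7.** For $j\ge1$, the true path is $j$-bad with probability at most $2\varepsilon_j$ under $\lambda$.

*Proof.* Each of the first $n_j$ ticks on a path is a leaf or forms a one-node cell. A cell without ticks is light. So a non-light cell with more than one node can only begin after $n_j$ ticks. There $t_j\ge n_j\gamma_j\ge N_j/\varepsilon_j$. By (2) and Markov's inequality, this happens with probability at most $\varepsilon_j$.

Now let $u\preceq u'$ lie in one light cell. The inputs are independent given a visit to $u'$, so
$$\Pr(\text{visit }u',\ \text{Alice marks }u,\ \text{Bob marks }u')=\Pr(\text{visit }u',\ \text{Alice marks }u)\,h_j^{\rm B}(u').$$
By lightness, the sum over $u'$ is at most $\gamma_j\Pr(\text{visit }u,\ \text{Alice marks }u)$. Sum over $u$ and add the symmetric term. The total is at most $\gamma_jN_j=\varepsilon_j$. ∎

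## 4. One round of the simulation

A round runs in stages and outputs a public node $V$. Between stages there is a public path and a node $\sigma$ on it. One player, the *holder*, knows $\sigma$. The holder also keeps a set $S$ of candidates for $\sigma$.

**Stage 0.** For a leaf $w$, let $a$ and $b$ be Alice's and Bob's $0$-caps on the path to $w$. A missing cap is replaced by $w$.

Alice uses Lemma 3, with reference law $Q$, to send a leaf $w$ with law $Q(w)f_x(a)$. Bob accepts with probability $g_y(b)/(3e^\Lambda)$. They repeat until he accepts. Each attempt succeeds with probability exactly $1/(3e^\Lambda)$.

If $a=b=w$, output $w$. Otherwise $a\ne b$, because a cap is entered by a move of its own player. They compare $a$ and $b$. The earlier node becomes $\sigma$ and its player becomes the holder. The set $S$ is the set of the holder's non-leaf $0$-caps. The public path is the path to $w$.

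**Stage $j\ge1$.** We describe the stage with Bob as holder. The other case is symmetric.

1. **Locate.** Bob announces the last node $v\in G_j$ with $v\preceq\sigma$, by its index among the grid nodes on the public path. He also says whether $\sigma=v$. If so, output $v$. Otherwise he replaces $S$ by $S\cap(\mathcal C_j(v)\setminus\{v\})$.

2. **Check.** With one comparison they determine whether Alice has a $j$-mark in $[v,\sigma]$. If so, the stage *fails*.

3. **Resample.** For an exit $w$ of the cell, let $a$ be Alice's first $j$-mark in $[v,w)$, and let $b$ be Bob's $j$-cap in $[v,w)$. A missing node is replaced by $w$. Bob defines
$$z=\sum_{s\in S}Q(s)g_y(s),\qquad R(w)=\frac{Q(w)g_y(b)}{z}\,\mathbf 1\{[v,w)\text{ meets }S\}.$$
He sends $w\sim R$ by Lemma 3, with reference law $Q(\cdot\mid v)$ on the exits. Let $s$ be the node of $S$ in $[v,w)$. Alice accepts with probability $e^{-\varepsilon_j}f_x(a)/f_x(v)$, and they compare $s$ with $a$. Unless she accepts and $s\prec a$, they discard $w$ and the stage *fails*.

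4. **Advance.** The public path becomes the path to $w$. If $a=b=w$, output $w$. Otherwise they compare $a$ and $b$.
   * If $b\prec a$, set $\sigma=b$. Bob remains the holder. He replaces $S$ by the set of his $j$-caps in the cell that lie below a node of $S$.
   * If $a\preceq b$, set $\sigma=a$. Alice becomes the holder, and $S$ becomes the set of her first $j$-marks along paths in the cell. This outcome also counts as a *failure*.

A failure in step 2 or 3 ends the stage and leaves the path, the holder and $\sigma$ unchanged. Whenever a stage ends without an output, stage $j+1$ begins.

### Exactness

The *record* $\xi$ lists the first holder and, for each later completed stage, the node $v$ and which of the four non-output outcomes occurred. It omits all other messages. The record and the holder's input determine $S$.

**Lemma 8.** Fix $(x,y)\in\operatorname{supp}\lambda$. The round is well defined. After each stage, the completion of the current node ($\sigma$, or the output if the round has ended) has law $P_{xy}$.

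Moreover, let $\xi$ be a record of positive probability after a stage $j$ with no output. Then $S$ lies in a $j$-cell $\mathcal C$ determined by $\xi$, and there is a set $W\subseteq\mathcal C$ such that:

(i) $\Pr(\sigma=u\mid x,y,\xi)\propto P_{xy}(u)\,\mathbf 1\{u\in S\cap W\}$.

(ii) $S$ is an antichain of $j$-marks of the holder, all $j$-low for the holder. All nodes of $W$ are $j$-low for the other player.

(iii) Membership in $W$ is constant on every segment $[u,u']\subseteq\mathcal C$ containing no $j$-mark of the other player.

(iv) Every node of $S\cap W$ is at or below a $0$-cap of some player.

*Proof.* In stage 0 the accepted leaf has law $Q(w)f_x(a)g_y(b)$. So the path follows the true walk until the earlier of $a$ and $b$. All claims hold with $W$ the set of internal nodes that are not at or below a $0$-cap of the non-holder.

Now consider stage $j\ge1$, with Bob as holder. Steps 1 and 2 do not move $\sigma$. Conditioning on the outcome of step 1 restricts $S$ as described. Define
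$$W'=\{u\in\mathcal C_j(v):[v,u]\text{ contains no }j\text{-mark of Alice}\}.$$
If step 2 fails, the claims hold with new set $(W\cap\mathcal C_j(v))\setminus W'$.

Suppose step 2 passes. Applying (iii) first to $[v,\sigma]$ and then to $[v,u]$ for $u\in W'$ gives $W'\subseteq W$. Hence the conditional law of $\sigma$ is now proportional to $P_{xy}$ on $S\cap W'$.

We have $z>0$, since $\sigma\in S$ and $P_{xy}(\sigma)>0$. By (ii), $S$ is an antichain and $s\preceq b$. Summing $Q(w)g_y(b)$ over the exits below $s$ therefore gives $Q(s)g_y(s)$, so $R$ is a probability distribution. By (ii) and Lemma 6(a), Alice's acceptance probability lies in $[e^{-2\varepsilon_j},1]$.

Given the inputs, the record, $v$, and the fact that step 2 passed, the proposal and the outcome of step 3 are independent of the old $\sigma$. So if step 3 fails, the claims hold with new set $W'$.

If step 3 succeeds, then $w$ has law proportional to
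$$Q(w)f_x(a)g_y(b)\,\mathbf 1\{[v,w)\text{ meets }S\cap W'\}.$$
Thus $s$ has law proportional to $P_{xy}$ on $S\cap W'$, which is the law of the old $\sigma$. Given $s$, the path follows the true walk until the earlier of $a$ and $b$. Neither replacing $\sigma$ by $s$ nor advancing along the true walk changes the law of the completion.

If $b\prec a$, the new $\sigma$ has law proportional to $P_{xy}$ on the nodes of the new $S$ that lie in $W'$. So take $W'$ as the new set.

If Alice becomes the holder, take as the new set the nodes of the cell that have a proper ancestor in Bob's old $S$ and are $j$-low for Bob. These two conditions say exactly that $s\prec a\preceq b$, which gives (i). Along a path, either condition can change only on leaving a $j$-mark of Bob, which gives (iii).

In both cases (ii) follows from the definitions, since $v$ is $j$-low for both players and caps are marks. Finally, in every case each node of the new $S\cap W$ is at or below a node of the old $S\cap W$. This gives (iv). ∎

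The number of stages is bounded. Indeed, for large $j$ the number $\gamma_j$ is smaller than every positive posterior probability $\mu_X(x)f_x(u)$ or $\mu_Y(y)g_y(u)$, and $n_j$ exceeds the size of the tree. Then $\sigma$ is a tick in $G_j$, and step 1 ends the round.

Let $J$ be the last stage, so that $V\in G_J$.

We note two facts for later use. First, suppose $v$ is announced in stage $j$. Since the cells are nested, $v$ determines all earlier announced nodes. So at most $4^j$ preceding records $\xi$ are compatible with $v$.

Second, Lemma 8 implies that the current node equals $u$ with probability at most $P_{xy}(u)$. With Bob as holder, Lemma 6(a) then gives
$$\Pr(\text{step 3 is reached with }\xi,v\mid x,y)\le\sum_{s\in S\cap W'}P_{xy}(s)\le e^{\varepsilon_j}f_x(v)\,z \tag{4}$$
whenever the left side is positive. Here $z$ depends only on $(\xi,v,y)$. We set $z=0$ for inputs $y$ incompatible with $(\xi,v)$.

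## 5. The cost of a round

Let $H$ be the public history of the round, and let $\Pi$ be the completion of $V$. Under $\mu$, define
$$\Gamma=I(XY;\Pi)-I(XY;\Pi\mid H),\qquad \Delta=I(X;Y)-I(X;Y\mid H),\qquad \phi=\Pr(V\text{ is a leaf}).$$

**Proposition 9.** For a suitable $\Lambda$ there are absolute constants $c_1,c_2,c_3>0$ such that
$$1+\mathbb E_\mu[\text{bits sent in the round}]\le c_1\Gamma+c_2\Delta+c_3\phi .$$

The proof takes up the rest of this section.

### 5.1 Failures are rare under $\lambda$

We claim that, for $j\ge1$,
$$\Pr\nolimits_\lambda(\text{stage }j\text{ fails})\le 8e^{-k_j}. \tag{5}$$
Write $\varepsilon=\varepsilon_j$.

Suppose the stage passes step 1, so that its cell has more than one node. If the cell is not light, or if step 2 fails, then every completion of the old $\sigma$ is $j$-bad. If step 4 fails, then every completion of the new $\sigma$ is $j$-bad, because it contains both $s$ and $a$. By Lemmas 7 and 8, these events have total probability at most $4\varepsilon$.

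If the proposal in step 3 has no $j$-mark of Alice in $[v,w)$, then $s\prec a$ automatically. She rejects with probability at most $2\varepsilon$.

It remains to count proposals in light cells that do contain a mark of Alice. Fix $\xi$, $v$ and $w$, with Bob as holder. Apply (4), and then Lemma 6(a) at Alice's first mark. Given $(x,y)$, the probability that $w$ is proposed with $(\xi,v)$ and that she has a mark in $[v,w)$ is at most
$$e^{2\varepsilon}\,zR(w)\sum_{u\in[v,w)}f_x(u)\,\mathbf 1\{u\text{ is a }j\text{-mark of Alice}\}.$$
The factor $zR(w)$ depends only on $y$. The sum depends only on $x$, and its mean is $\sum_{u\in[v,w)}h_j^{\rm A}(u)\le\gamma_j$. Averaging under $\lambda$ and summing over $w$ therefore gives at most
$$e^{2\varepsilon}\gamma_j\,\mathbb E z\le e^{2\varepsilon}\gamma_j\sum_{s\in\mathcal C_j(v)}Q(s)h_j^{\rm B}(s).$$
Sum over cells, records and both holders. By (2), the total is at most $e^{2\varepsilon}4^j\gamma_jN_j\le 2\cdot4^j\varepsilon$.

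The failure probability is thus at most $(6+2\cdot 4^j)e^{-2k_j}$. Since $4^j=k_j^2\le e^{k_j}$, this proves (5).

Let $Z$ be the largest $k_j$ over all failed stages, or $0$ if none fails. It is a function of $H$, and (5) gives $\mathbb E_\lambda e^{Z/2}\le C$. By Lemma 4,
$$\mathbb E_\mu Z\le C+2\Delta. \tag{6}$$

From now on, expectations are under $\mu$. Put
$$M=\max_{u\preceq V}\ \ln\max\{f_X(u),g_Y(u)\}\ge0 .$$
Suppose $J\ge1$. The output is at or below a node of the set $S\cap W$ with which stage $J$ began. Hence $M\ge\Lambda$ by Lemma 8(iv).

If stage $J-1$ failed, then $k_J\le2Z$. If it did not, then that set $S$ consists of $(J-1)$-caps, so $M\ge\Lambda k_J/2$. If instead $J=0$, then $V$ is a leaf. Together with (6), these facts give
$$\mathbb E k_J\le C+4\Delta+\frac{2\,\mathbb EM}{\Lambda},\qquad\quad 1\le\phi+\frac{\mathbb EM}{\Lambda}. \tag{7}$$

### 5.2 Communication

We claim that
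$$\mathbb E[\text{bits}]\le C_\Lambda(\mathbb E k_J+\Delta). \tag{8}$$

There are at most $3J+1$ comparisons, and Lemma 5 covers their cost. The sampling in stage 0 costs $C_\Lambda$ in expectation, by Lemma 3. By (3), the other messages of stage $j\ge1$, apart from the Poisson index, cost at most $C_\Lambda k_j$. Also $\sum_{j\le J}k_j\le2k_J$.

Let $\Upsilon_j$ be the Poisson index sent in stage $j\ge1$, or $0$ if none is sent. With Bob as holder, the proposal satisfies
$$\frac{R(w)}{Q(w\mid v)}\le\frac{3e^{L_j}Q(v)}{z}.$$
Multiply the bound of Lemma 3 by the probability of reaching step 3. By (4), the factor $z$ cancels. Since $v$ is $(j-1)$-low for Alice, $f_x(v)\le e^{L_j}$. The other holder is symmetric, so for every $(x,y)$,
$$\mathbb E[\Upsilon_j\mid x,y]\le 1+9e^{2L_j}\,4^j\sum_{v\in G_j}Q(v)\le 1+9e^{2L_j}4^jB_j\le e^{C_\Lambda k_j}.$$
Use $\ln\Upsilon\le t+\Upsilon e^{-t}$ with $t=2C_\Lambda k_j$. This gives
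$$\mathbb E\big[\mathbf 1\{\Upsilon_j\ge1\}\ln\Upsilon_j\big]\le 2C_\Lambda k_j\Pr(J\ge j)+e^{-k_j}.$$
Summing over $j$ proves (8).

### 5.3 Progress

We claim that
$$\Gamma\ge\tfrac12\mathbb EM-2\ln\Lambda-C\,\mathbb Ek_J. \tag{9}$$

By Lemma 8, $I(XY;\Pi)=\mathbb E\ln\frac{P_{XY}(\Pi)}{Q_\mu(\Pi)}$. Mutual information is at most the average divergence from any reference law. Since $H$ determines $V$, this gives
$$I(XY;\Pi\mid H)\le\mathbb E\ln\frac{P_{XY}(\Pi\mid V)}{Q_\mu(\Pi\mid V)}.$$
Subtracting,
$$\Gamma\ge\mathbb E\ln\frac{P_{XY}(V)}{Q_\mu(V)}.$$

Let $\Theta=1+f_X(V)+g_Y(V)$. We have $\Pr(V=v,J=j\mid x,y)\le P_{xy}(v)$. The expectations in (1) involve only the marginals, so they also hold under $\mu$. Therefore
$$\mathbb E\left[\frac{\Theta\,Q_\mu(V)}{3\cdot2^{J+1}B_J\,P_{XY}(V)}\right]\le\sum_{j\ge0}\frac1{2^{j+1}B_j}\sum_{v\in G_j}Q_\mu(v)\le1 .$$
Jensen's inequality and (3) now give
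$$\Gamma\ge\mathbb E\ln\Theta-2\ln\Lambda-C\,\mathbb Ek_J .$$

It remains to compare $\ln\Theta$ with $M$. Under $P_{xy}$, both $1/f_x$ and $1/g_y$ are nonnegative supermartingales along the path. By the maximal inequality, $f_x$ reaches $e^n$ and later falls below $e^{n/2}$ with probability at most $e^{-n/2}$. The same holds for $g_y$.

Since $V$ lies on the path to $\Pi$, it follows that
$$\Pr(\lfloor M\rfloor=n,\ \ln\Theta<n/2)\le2e^{-n/2}.$$
As $\ln\Theta\ge0$, we obtain
$$\mathbb E\ln\Theta\ge\tfrac12\mathbb E\lfloor M\rfloor-\sum_{n\ge1}ne^{-n/2}\ge\tfrac12\mathbb EM-C.$$
Since $k_J\ge1$, this proves (9).

### 5.4 Choice of $\Lambda$

Combine (9) with the first inequality in (7). For an absolute constant $C_1$,
$$\Big(\frac12-\frac{C_1}{\Lambda}\Big)\mathbb EM\le\Gamma+C_1\Delta+(C_1+2\ln\Lambda).$$
By the second inequality in (7), we may multiply the last bracket by $\phi+\mathbb EM/\Lambda$. Fix $\Lambda\ge2$ so large that $2C_1+2\ln\Lambda\le\Lambda/4$. Rearranging gives
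$$\mathbb EM\le4\Gamma+4C_1\Delta+\Lambda\phi .$$
Finally, (7) and (8) give $1+\mathbb E[\text{bits}]\le C_\Lambda(\mathbb EM+\Delta+\phi)$. Substituting the bound on $\mathbb EM$ proves Proposition 9. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Since $I^{\rm ext}\le I^{\rm int}+I(X;Y)$, it suffices to achieve $C(I^{\rm ext}+I(X;Y)+1)$. This bound is affine in $I^{\rm ext}$, so we may fix the original public coins and average at the end.

We may also assume that $\mu$ has full support. To arrange this, mix in the uniform distribution with a weight at most $1/2$. By continuity, the weight can be chosen so small that both information quantities increase by at most $1$. The expected cost under the original $\mu$ is at most twice the cost under the mixture.

Run one round. If $V$ is a leaf, output the corresponding original transcript. Otherwise replace the tree by the subtree at $V$, and replace $\mu$ by the public posterior $\mu(\cdot\mid H)$. Recompute $\lambda$, balance the tree again, and repeat with fresh randomness. Every fixed input pair almost surely remains in the support of the posterior.

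Let $\mathcal I_m$ be the external information cost of the instance that remains after $m$ rounds. Let $\mathcal D_m$ be the mutual information between its inputs. Both are nonnegative random variables, and we freeze them on termination. Conditionally on the past, their expected decreases in the next round are exactly that round's $\Gamma$ and $\Delta$.

At most one round outputs a leaf. Summing Proposition 9 over the first $m$ rounds therefore gives
$$\mathbb E[\text{rounds executed}+\text{bits sent}]\le c_1\mathcal I_0+c_2\mathcal D_0+c_3=c_1I^{\rm ext}+c_2I(X;Y)+c_3 .$$
Letting $m\to\infty$ proves the communication bound. It also proves almost sure termination, and this holds on every input because $\mu$ has full support.

By Lemma 8 and induction, completing the node reached after $m$ rounds yields the original transcript law on every input. This completion equals the simulation's output unless more than $m$ rounds are used. The probability of that event tends to zero, so the simulation is exact. ∎

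**Proof of Corollary 2.** We use the direct sum theorem for information [2, 6]. It states that a $T$-bit protocol for $F^n$ with error at most $\epsilon$ under $\mu^n$ yields a finite protocol for $F$ with error at most $\epsilon$ under $\mu$ and internal information cost $O(T/n)$.

Apply Theorem 1 to that protocol. Abort when the communication would exceed $1/\delta$ times the bound on its expectation. By Markov's inequality this adds at most $\delta$ to the error. The randomness can then be fixed by averaging. ∎
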